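\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathfrak C}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\eL}{\equiv^{\mathrm L}}
\newcommand{\di}{d^{\mathrm{ind}}}
\newcommand{\dm}{d^{\mathrm{mod}}}
\newcommand{\off}{\rightsquigarrow}

\title{Nonforking implies $G$-compactness in every theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hrushovski and Pillay proved that in an NIP theory, Lascar strong types and compact strong types coincide on any type that does not fork over its base. We prove this for every first-order theory. In particular, every theory is $G$-compact over every extension base. Over an extension base, two tuples $a,b$ have the same Lascar strong type if and only if $a\equiv_M c\equiv_N b$ for some tuple $c$ and two models $M,N$ containing the base. The number two is optimal. We also prove, in every theory, that $G^{000}_A=G^{00}_A$ for each definable group with a strongly $f$-generic type over $A$.
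\end{abstract}

\section{Introduction}

Let $T$ be a complete theory with monster model $\C$, and let $A$ be a small set. Tuples are small and may be infinite. Write $a\sim_A b$ if $a,b$ begin an infinite $A$-indiscernible sequence. Equality of Lascar strong types, $\eL_A$, is the transitive closure of $\sim_A$. It is also the transitive closure of the relation ``$a\equiv_M b$ for some model $M\supseteq A$''. These two descriptions give two graph distances, $\di_A$ and $\dm_A$. Both are called the Lascar distance in the literature, and
\[
\dm_A\le \di_A\le 2\,\dm_A .
\]
Equality of compact (Kim--Pillay) strong types is the finest bounded equivalence relation type-definable over $A$. The theory is \emph{$G$-compact over $A$} if this relation agrees with $\eL_A$ on all tuples. There are theories that are not $G$-compact \cite{CLPZ}. The set $A$ is an \emph{extension base} if no complete type over $A$ forks over $A$.

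\subsection*{Previous results}

The first main theorem of Hrushovski and Pillay \cite[Lemma 2.9, Corollary 2.10]{HP} says that if $T$ has NIP and $p\in S(A)$ does not fork over $A$, then Lascar and compact strong types over $A$ coincide on the realizations of $p$. In fact $a\eL_A b$ implies $\di_A(a,b)\le2$ there. The following other cases of $G$-compactness are known.
\begin{itemize}
\item Simple theories, over any set (Kim \cite{Kim}).
\item $\mathrm{NTP}_2$ theories, over an extension base (Ben Yaacov and Chernikov \cite{BYC}). Their bound $\di_A\le3$ was improved to $2$ by Ben Yaacov and Simon \cite[Theorem 2.4]{Simon}.
\item $\mathrm{NSOP}_1$ theories in which every set is an extension base (Dobrowolski, Kim and Ramsey \cite{DKR}).
\item Amenable theories, over $\emptyset$, with the bound $\dm_\emptyset\le4$ (Hrushovski, Krupi\'nski and Pillay \cite[Theorem 4.1]{HKP}). A theory is \emph{amenable} if every type over $\emptyset$ extends to an automorphism-invariant global Keisler measure.
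\end{itemize}

For an $A$-definable group $G$, let $G^{00}_A$ and $G^{000}_A$ be the smallest subgroups of bounded index that are, respectively, type-definable over $A$ and invariant over $A$. A global type of $G$ is \emph{strongly $f$-generic over $A$} if none of its left translates forks over $A$. (In \cite{HP} such a type is called left $f$-generic.) The existence of such a type implies $G^{000}_A=G^{00}_A$ in NIP theories \cite[Proposition 5.6]{HP}. Montenegro, Onshuus and Simon \cite[Theorem 3.18]{MOS} extended this to $\mathrm{NTP}_2$ theories, for $A$ a model. In arbitrary theories, Krupi\'nski and Pillay \cite{KP}, building on Massicot and Wagner \cite{MW}, obtained the same equality over a model from a different hypothesis, the existence of a translation-invariant Keisler measure.

\subsection*{New results}

Each result above assumes either a tameness property of the theory or an invariant measure. We show that nonforking alone suffices.

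\begin{main}\label{A}
Let $T$ be any complete theory and $A$ any small set.
\begin{enumerate}
\item[(1)] Suppose that $p\in S(A)$ does not fork over $A$. For all $a,b\models p$,
\[
a\eL_A b\iff \di_A(a,b)\le4 .
\]
Hence Lascar and compact strong types over $A$ coincide on the realizations of $p$.
\item[(2)] Suppose that $A$ is an extension base. For all tuples $a,b$,
\[
a\eL_A b\iff a\equiv_M c\equiv_N b\ \text{ for some $c$ and some models $M,N\supseteq A$}.
\]
Hence $T$ is $G$-compact over $A$. The bound $\dm_A\le2$ is optimal.
\end{enumerate}
\end{main}

\begin{main}\label{B}
Let $G$ be an $A$-definable group, in any theory, with a strongly $f$-generic type over $A$. Then
\[
G^{000}_A=G^{00}_A=P^4,\qquad\text{where } P=\{g^{-1}h: g,h\in G,\ g\sim_A h\}.
\]
If $A$ is a model, this group also equals $D^2$, where $D=\{g^{-1}h:g,h\in G,\ g\equiv_A h\}$.
\end{main}

Theorem \ref{A} contains all the cases of $G$-compactness listed above. It also improves the bound of \cite[Theorem 4.1]{HKP} from $4$ to $2$.

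\begin{corollary}
In an amenable theory, $a\eL_\emptyset b$ implies $\dm_\emptyset(a,b)\le2$.
\end{corollary}
\begin{proof}
An invariant measure vanishes on every dividing formula: if $n$ sets of measure $\varepsilon$ are $k$-inconsistent, then $n\varepsilon<k$. So it vanishes on every forking formula, and $\emptyset$ is an extension base.
\end{proof}

We do not know whether the constant $4$ in Theorem \ref{A}(1) is optimal for arbitrary theories. In the NIP and $\mathrm{NTP}_2$ cases quoted above it can be replaced by $2$. The companion result of \cite{HP}, that global nonforking types are Borel definable over $\mathrm{bdd}(A)$, does not extend to all theories: it already fails in the random graph.

\subsection*{Method}

Our starting point is a step in the proof of the independence theorem of \cite{BYC}. Nondividing lets one amalgamate types after passing from a diagonal pair $(u_0,a_0)$ of an indiscernible sequence to an off-diagonal pair $(u_0,a_1)$. Lemmas \ref{criteria} and \ref{onestep} below record this step. The resulting amalgam may fork, so the step cannot be repeated. In \cite{BYC} this is overcome by the chain condition, which fails in general theories.

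The new idea is to merge successive steps into one. We replace a nonforking tuple by a nonforking indiscernible sequence of its copies (Lemma \ref{lift}). One step performed on this whole sequence then yields one step for the original tuple (Lemma \ref{absorb}). The repeated replacement of tuples by sequences is reminiscent of the tree constructions of \cite{KR}. It gives an amalgamation theorem valid in every theory, Theorem \ref{amalg}, from which the main results follow.

\section{Preliminaries}

We name the elements of $A$ by constants. So from now on $A=\emptyset$, and we drop the subscript. ``Model'' means a small elementary substructure of $\C$. Constant sequences count as indiscernible. A \emph{subtuple} of $z$ is any tuple formed from coordinates of $z$.

Write $c\ind B$ if $\tp(c/B)$ does not fork over $\emptyset$. In particular, $c\ind\emptyset$ says that $\tp(c)$ does not fork, and is not automatic. We use the following standard facts, valid in every theory. See \cite[Chapter 7]{TZ} and, for (F3), the proof of \cite[Remark 2.8]{HP}.

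\begin{enumerate}
\item[(F1)] The relation $\ind$ is invariant under automorphisms. Also $c\ind B$ if and only if $c_0\ind B_0$ for all finite subtuples $c_0$ of $c$ and all finite $B_0\subseteq B$.
\item[(F2)] (Extension.) If $c\ind B$ and $B\subseteq B'$, there is $c'\equiv_Bc$ with $c'\ind B'$.
\item[(F3)] (Left transitivity.) If $c\ind B$ and $c'\ind Bc$, then $cc'\ind B$.
\item[(F4)] (Nondividing.) If $c\ind b_0$ and $(b_i)_{i<\omega}$ is indiscernible, there is $c'$ with $c'b_i\equiv cb_0$ for all $i$.
\item[(F5)] (Erd\H os--Rado extraction.) Given a sufficiently long sequence of tuples of a fixed length, there is an indiscernible sequence indexed by $\omega+1$, each of whose finite increasing subsequences has the same complete type as some increasing subsequence of the given one.
\item[(F6)] If $N$ is a model and $z\equiv_Nz'$, there is a sequence $J$, of any prescribed small infinite length, such that $zJ$ and $z'J$ are both indiscernible. (Take a Morley sequence over $Nzz'$ of a global coheir of $\tp(z/N)$.)
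\end{enumerate}

On tuples of a fixed length, $\sim$ is reflexive and symmetric. It is defined by a partial type $\Theta(x,x')$, which we take to be closed under conjunction. If $a\eL a'$, then for every $b$ there is $b'$ with $ab\eL a'b'$. On the realizations of a complete type, equality of compact strong types is the finest bounded equivalence relation type-definable over $\emptyset$ \cite[4.18]{LP}. So the assertions beginning with ``Hence'' in Theorem \ref{A} follow from the distance bounds.

\section{Off-diagonal types}

\begin{definition}
Let $u,a$ be tuples and $\pi(x,w)$ a partial type over $\emptyset$. Write
\[
(u,a)\off\pi
\]
if there is a sequence $(u_i,a_i)_{i<\omega}$ such that $u_ia_i\equiv ua$ for all $i$, and $\models\pi(u_i,a_j)$ for all $i<j$.
\end{definition}

This depends only on $\tp(ua)$ and $\pi$. By Ramsey's theorem and compactness, the witnessing sequence can be taken indiscernible and of any small infinite length.

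\begin{lemma}\label{criteria}
\leavevmode
\begin{enumerate}
\item[(a)] If $\models\pi(u,a)$, then $(u,a)\off\pi$.
\item[(b)] If $(a_j)_{j<\omega}$ is indiscernible and $\models\pi(u,a_j)$ for all $j\ge1$, then $(u,a_0)\off\pi$.
\item[(c)] If $(u_i)_{i\le\omega}$ is indiscernible and $\models\pi(u_i,a)$ for all $i<\omega$, then $(u_\omega,a)\off\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use the constant sequence. For (b), choose $u_i$ with
\[
u_ia_ia_{i+1}\ldots\equiv ua_0a_1\ldots .
\]
For (c), choose $a_j$, for $j<\omega$, with
\[
u_0\ldots u_{j-1}u_ja_j\equiv u_0\ldots u_{j-1}u_\omega a .
\]
In both cases $(u_i,a_i)_{i<\omega}$ is the required sequence.
\end{proof}

\begin{lemma}\label{onestep}
If $(u,a)\off\pi$ and $h\ind ua$, there is $u'$ with $hu'\equiv hu$ and $\models\pi(u',a)$.
\end{lemma}
\begin{proof}
Take an indiscernible witnessing sequence $(u_i,a_i)_{i<\omega}$ with $u_0a_0=ua$. By (F4) there is $h^*$ with $h^*u_ia_i\equiv hua$ for all $i$. Then $h^*u_0\equiv hu$, $h^*a_1\equiv ha$ and $\models\pi(u_0,a_1)$. Let $u'$ be the image of $u_0$ under an automorphism sending $h^*a_1$ to $ha$.
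\end{proof}

\begin{lemma}[Absorption]\label{absorb}
Let $(u_i)_{i\le\omega}$ be indiscernible and put $U=(u_i)_{i<\omega}$. Suppose that
\[
u_\omega\ind Ua\qquad\text{and}\qquad (U,a)\off\bigwedge_{i<\omega}\pi(x_i,w).
\]
Then $(u_\omega,a)\off\pi$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{onestep} to $(U,a)$ with $h=u_\omega$. We get $U'=(u'_i)_{i<\omega}$ with $u_\omega U'\equiv u_\omega U$ and $\models\pi(u'_i,a)$ for all $i<\omega$. The sequence $U'$ followed by $u_\omega$ is indiscernible, so Lemma \ref{criteria}(c) applies.
\end{proof}

\begin{lemma}[Lifting]\label{lift}
Suppose that $(y,z)\off\rho$ and $c\ind yz$. Then there is an indiscernible sequence $(c_i,y_i)_{i\le\omega}$ with $c_\omega y_\omega=cy$ such that, for $C=(c_i)_{i<\omega}$ and $Y=(y_i)_{i<\omega}$,
\[
\models\rho(y_i,z)\ \text{ for all } i<\omega,\qquad C\ind Yz,\qquad c\ind Cz .
\]
\end{lemma}
\begin{proof}
Let $(y^*_i,z^*_i)_{i<\lambda}$ witness $(y,z)\off\rho$, where $\lambda$ is large enough to apply (F5) to tuples of the length of $cyz$. Let $B$ be the set of all coordinates of this sequence. By (F1) and (F2), choose $c^*_i$ recursively so that
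\[
c_i^*y_i^*z_i^*\equiv cyz\qquad\text{and}\qquad c_i^*\ind Bc^*_{<i}.
\]
By (F3), every nonempty finite subsequence of $(c_i^*)$ is $\ind B$.

Apply (F5) to $(c_i^*,y_i^*,z_i^*)_{i<\lambda}$, obtaining an indiscernible sequence $(c_i,y_i,z_i)_{i\le\omega}$. After an automorphism, its last term is $(c,y,z)$. For $1\le n<\omega$, consider the conditions
\[
\models\rho(y_i,z_\omega)\ \ (i<n),\qquad c_{<n}\ind y_{<n}z_\omega,\qquad c_\omega\ind c_{<n}z_\omega .
\]
They depend only on the complete type of the terms indexed by $0,\ldots,n-1,\omega$. The corresponding conditions hold for every increasing subsequence of length $n+1$ of the original sequence, so they hold here. Now use finite character, (F1).
\end{proof}

\section{An amalgamation theorem for arbitrary theories}

\begin{theorem}\label{amalg}
Let $\kappa\ge|T|$ be an infinite cardinal. Let $\Lambda$ be a Lascar strong type of tuples of length at most $\kappa$, and let $F\subseteq\Lambda$ be finite and nonempty. There is a tuple $z$, of length less than $\beth_\omega(\kappa)$, with the following property.

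For every tuple $y$ of length at most $\kappa$ there is a subtuple $e$ of $z$, with $e\in\Lambda$, such that whenever
\[
f\in F,\qquad c\ind yf,\qquad h\ind cf,
\]
there are $c',h'$ with
\[
c'y\equiv cy,\qquad h'c'\equiv hc,\qquad h'e\equiv hf .
\]
\end{theorem}

The point is that one $e$ serves for all $f\in F$. Note also that $z$ may be replaced by any conjugate over $F$, since an automorphism fixing $F$ preserves $\Lambda$.

To prove the theorem by induction, we need a statement about families of tuples. For complete types $Q(x,v)$ and $R(v,w)$, put
\[
(Q\circ R)(x,w)\ =\ \exists v\,\bigl(Q(x,v)\wedge R(v,w)\bigr).
\]
By compactness, this condition is given by a partial type over $\emptyset$.

\begin{definition}\label{reach}
Let $a$ be a subtuple of $z$. Let $R(v,w)$ be a complete type, with $v$ matching $y$ and $w$ matching $a$. We say that $(y,z,a)$ \emph{reaches} $R$ if the following holds. For every complete type $Q(x,v)$, with $x$ of any small length, and every small family $(c_s,y_s)_{s\in S}$ satisfying
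\begin{equation}\label{family}
y_s\equiv_zy\ \text{ and }\ \models Q(c_s,y_s)\ \text{ for all }s\in S,\qquad \bar c\ind\bar yz,
\end{equation}
where $\bar c=(c_s)_{s\in S}$ and $\bar y=(y_s)_{s\in S}$, we have
\[
(\bar c,a)\off\bigwedge_{s\in S}(Q\circ R)(x_s,w).
\]
\end{definition}

This notion is invariant under automorphisms. By Lemma \ref{criteria}(a),
\begin{equation}\label{base}
(y,a,a)\text{ reaches }\tp(y,a).
\end{equation}

\begin{lemma}\label{step}
Let $(z_j)_{j<\omega}$ be indiscernible. Let $a_j$ be a subtuple of $z_j$, in the same position for all $j$. Let $\hat z$ be a tuple containing all the $z_j$. Suppose that $yz_j\equiv yz_1$ for all $j\ge1$, and that $(y,z_1,a_1)$ reaches $R$. Then $(y,\hat z,a_0)$ reaches $R$.
\end{lemma}
\begin{proof}
Let $Q$ and $(c_s,y_s)_{s\in S}$ satisfy \eqref{family} with $\hat z$ in place of $z$. Put
\[
\pi(\bar x,w)=\bigwedge_{s\in S}(Q\circ R)(x_s,w).
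\]
We must show that $(\bar c,a_0)\off\pi$.

Let $\rho(\bar v,t)$ be the partial type saying that $v_st\equiv yz_1$ for every $s\in S$. For $j\ge1$ we have $y_sz_j\equiv yz_j\equiv yz_1$, so $\models\rho(\bar y,z_j)$. By Lemma \ref{criteria}(b), $(\bar y,z_0)\off\rho$.

Since $\bar c\ind\bar yz_0$, Lemma \ref{lift} gives an indiscernible sequence $(\bar c_i,\bar y_i)_{i\le\omega}$ with last term $(\bar c,\bar y)$. Write $\bar c_i=(c_{i,s})_{s\in S}$ and $\bar y_i=(y_{i,s})_{s\in S}$, and put $C=(\bar c_i)_{i<\omega}$ and $Y=(\bar y_i)_{i<\omega}$. The lemma and indiscernibility give
\begin{equation}\label{newfamily}
y_{i,s}z_0\equiv yz_1\ \text{ and }\ \models Q(c_{i,s},y_{i,s})\ \text{ for all }(i,s)\in\omega\times S,\qquad C\ind Yz_0,
\end{equation}
and also
\begin{equation}\label{top}
\bar c\ind Cz_0 .
\end{equation}

Let $\alpha$ be an automorphism with $\alpha(z_0)=z_1$, so that $\alpha(a_0)=a_1$. By \eqref{newfamily}, the image under $\alpha$ of the family $(c_{i,s},y_{i,s})_{(i,s)\in\omega\times S}$ satisfies \eqref{family} with $z_1$ in place of $z$. We use that $(y,z_1,a_1)$ reaches $R$ and then apply $\alpha^{-1}$. This gives
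\[
(C,a_0)\off\bigwedge_{i<\omega}\pi(\bar x_i,w).
\]
By \eqref{top}, $\bar c\ind Ca_0$. Lemma \ref{absorb}, applied to $(\bar c_i)_{i\le\omega}$, now gives $(\bar c,a_0)\off\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amalg}]
Put $\mu=\beth_\omega(\kappa)$. Call a tuple $z$ a \emph{witness} for a finite nonempty set $F\subseteq\Lambda$ if:
\begin{itemize}
\item $|z|<\mu$, and each member of $F$ is a subtuple of $z$;
\item for every $y$ of length at most $\kappa$, there is a subtuple $e$ of $z$, with $e\in\Lambda$, such that $(y,z,f)$ reaches $\tp(y,e)$ for all $f\in F$.
\end{itemize}
By \eqref{base}, every singleton has a witness.

\medskip\noindent\emph{Claim. Suppose that $F$ has a witness, $f_0\in F$, and $f_1\equiv_Nf_0$ for a model $N$. Then $F\cup\{f_1\}$ has a witness.}
\medskip

Let $z$ be a witness for $F$. Choose an automorphism $\tau$ fixing $N$ with $\tau(f_0)=f_1$, and put $z'=\tau(z)$. By (F6), there is a sequence $J$ of length $(2^{\kappa+|z|})^+$ such that $zJ$ and $z'J$ are indiscernible. Let $\hat z=zz'J$. Then $|\hat z|<\mu$, and $\hat z$ contains the members of $F\cup\{f_1\}$.

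Let $y$ have length at most $\kappa$. By the pigeonhole principle, $J$ has an increasing subsequence $z_1,z_2,\ldots$ whose terms have the same type over $y$. Let $\alpha$ be an automorphism with $\alpha(z)=z_1$. Since $z\sim z_1$, we have $f_0\sim\alpha(f_0)$, and so $\alpha(\Lambda)=\Lambda$. Apply the witness property of $z$ to $\alpha^{-1}(y)$, and then apply $\alpha$. We obtain a subtuple $e$ of $z_1$, with $e\in\Lambda$, such that
\[
(y,z_1,\alpha(f))\text{ reaches }\tp(y,e)\qquad\text{for all }f\in F.
\]
Lemma \ref{step}, applied to the sequence $z,z_1,z_2,\ldots$, shows that $(y,\hat z,f)$ reaches $\tp(y,e)$ for each $f\in F$. The tuple $f_1$ occupies in $z'$ the position that $\alpha(f_0)$ occupies in $z_1$. So Lemma \ref{step}, applied to $z',z_1,z_2,\ldots$, shows that $(y,\hat z,f_1)$ also reaches $\tp(y,e)$. Thus $\hat z$ is a witness for $F\cup\{f_1\}$, and the claim is proved.

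\medskip
Any two members of $\Lambda$ are joined by a finite chain in which consecutive terms have the same type over some model. So the given set $F$ is contained in a finite set obtained from a singleton by finitely many applications of the claim. A witness $z$ for that set is a witness for $F$.

Given $y$, take $e$ as in the definition of a witness, and put $R=\tp(y,e)$. Let $f\in F$, $c\ind yf$ and $h\ind cf$, and put $Q=\tp(c,y)$. By (F2), there is $c^*\equiv_{yf}c$ with $c^*\ind yz$. Definition \ref{reach}, applied to the one-element family $(c^*,y)$, gives $(c^*,f)\off Q\circ R$. Hence $(c,f)\off Q\circ R$. By Lemma \ref{onestep}, there are $c'',y''$ with
\[
hc''\equiv hc,\qquad c''y''\equiv cy,\qquad y''f\equiv ye .
\]
Let $c',h'$ be the images of $c'',h$ under an automorphism sending $y''f$ to $ye$. They have the required properties.
\end{proof}

\section{Proof of Theorem \ref{A}}

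In both parts, the implication from right to left is immediate. So fix $a\eL b$. Let $L$ be the Lascar strong type of $a$, and let $\Lambda$ be the Lascar strong type of the pair $(a,b)$. If $(a^*,b^*)\in\Lambda$, then $a^*,b^*\in L$ and $a^*b^*\equiv ab$. Put $\kappa=|T|+|a|+\aleph_0$.

\subsection*{Part (1)}

Assume that $p=\tp(a)$ does not fork. By compactness, it suffices to prove the following for each $\theta\in\Theta$:
\begin{equation}\label{goal1}
\text{there are $x_1,x_2,x_3$ with }\ a\sim x_1\sim x_2\sim x_3\ \text{ and }\models\theta(x_3,b).
\end{equation}

Choose $a_1,a_2,\ldots\in L$ with $\models\neg\theta(a_i,a_j)$ for all $i<j$, for as long as possible. This process stops. Otherwise Ramsey's theorem and compactness would give an indiscernible sequence whose first two terms fail $\theta$. So we get $a_1,\ldots,a_m\in L$ such that every $x\in L$ satisfies $\theta(a_\ell,x)$ for some $\ell$.

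Choose $b_\ell$ with $f_\ell=(a_\ell,b_\ell)\in\Lambda$. Apply Theorem \ref{amalg} with $F=\{f_1,\ldots,f_m\}$ and $y=(a_1,\ldots,a_m)$. It gives $e=(a^*,b^*)\in\Lambda$. Since $b^*\in L$, we can fix $\ell$ with
\[
\models\theta(a_\ell,b^*).
\]

As $p$ does not fork, (F2) and (F5) give an indiscernible sequence $(g_i)_{i<\omega}$ of realizations of $p$ with $g_i\ind g_{<i}$. Using (F1) and (F2) twice, choose $c$ and then $h$ so that
\[
a_\ell\,c\,h\equiv g_0g_1g_2,\qquad c\ind yf_\ell,\qquad h\ind cf_\ell .
\]
Any two of $a_\ell,c,h$ are related by $\sim$.

Let $c',h'$ be given by Theorem \ref{amalg} for $f=f_\ell$. From $h'e\equiv hf_\ell$ we get $a^*\sim h'$. From $h'c'\equiv hc$ we get $h'\sim c'$. From $c'y\equiv cy$ we get $c'\sim a_\ell$. Thus
\[
a^*\sim h'\sim c'\sim a_\ell\qquad\text{and}\qquad\models\theta(a_\ell,b^*).
\]
Since $a^*b^*\equiv ab$, this proves \eqref{goal1}. \qed

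\subsection*{Part (2)}

Assume that $\emptyset$ is an extension base. By (F1), $u\ind\emptyset$ for every tuple $u$, finite or infinite. Let $r(v)$ be the type of an enumeration of a model of size at most $\kappa$. Every realization of $r$ enumerates a model. Put $\nu=(2^\kappa)^+$ and $\mu=\beth_\omega(\kappa)$. We need two observations about tuples of length at most $\kappa$.

\medskip\noindent
(i) \emph{If $u\sim u'$, there is $h\models r$ with $h\ind uu'$ and $u\equiv_hu'$.}

Extend $u,u'$ to an indiscernible sequence $I=(u_i)_{i<\nu}$, and choose $h\models r$ with $h\ind I$. There are $i<j$ with $u_i\equiv_hu_j$. Apply an automorphism sending $u_iu_j$ to $uu'$.

\medskip\noindent
(ii) \emph{If $K$ is a $\mu$-saturated model, then for every $c$ there is a tuple $u$ in $K$ with $u\sim c$.}

Choose $u_i$ in $K$, for $i<\nu$, with $u_i\equiv_{u_{<i}}c$. Then $u_iu_j\equiv u_ic$ for $i<j$. There is an infinite set of indices $i$ on which $\tp(u_i,c)$ is constant. All increasing pairs from the corresponding subsequence have this same type. By Ramsey's theorem and compactness, it is the type of the first two terms of an indiscernible sequence. So $u_i\sim c$ for these $i$.

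\medskip
By compactness, it suffices to prove the following for each finite set $\Delta$ of formulas $\varphi(x,v)$:
\begin{equation}\label{goal2}
\text{there are $c$ and $h,y\models r$ with }\ a\equiv_hc\ \text{ and }\models\bigwedge_{\varphi\in\Delta}\bigl(\varphi(c,y)\leftrightarrow\varphi(b,y)\bigr).
\end{equation}

Fix $y\models r$. By (F2), there is a $\mu$-saturated model $K$ with $K\ind y$. Define the \emph{colour} of $u\in L$ to be $\{\varphi\in\Delta:{}\models\varphi(u,y)\}$. Let $\Gamma$ be the finite set of colours of those members of $L$ that lie in $K$.

Fix a model $K_0\prec K$ of size at most $\kappa$. Tuples with the same type over $K_0$ have the same Lascar strong type. Since $K$ realizes $\tp(a/K_0)$, the set $\Gamma$ is nonempty. For each $t\in\Gamma$ we make the following choices.
\begin{enumerate}
\item Take $u\in L$ lying in $K$ and of colour $t$. Then $u\ind y$, so there is $c_t\equiv_yu$ with $c_t\ind yK$. As $y$ enumerates a model, $c_t\in L$. The colour of $c_t$ is $t$.
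\item By (ii), take $a_t$ in $K$ with $a_t\sim c_t$. Then $a_t\in L$.
\item Take $b_t$ with $f_t=(a_t,b_t)\in\Lambda$. Replacing $b_t$ by a realization of $\tp(b_t/K_0a_t)$, we may assume that it lies in $K$. Then $c_t\ind yf_t$.
\item By (i) and (F2), take $h_t\models r$ with $h_t\ind c_tf_t$ and $a_t\equiv_{h_t}c_t$.
\end{enumerate}

Let $z$ be given by Theorem \ref{amalg} for $F=\{f_t:t\in\Gamma\}$. The members of $F$ lie in $K$, the model $K$ is $\mu$-saturated, and $|z|<\mu$. After replacing $z$ by a conjugate over $F$, we may therefore assume that $z$ lies in $K$.

Apply the property of $z$ to $y$. We get $e=(a^*,b^*)\in\Lambda$ lying in $K$. So the colour $t$ of $b^*$ belongs to $\Gamma$. For this $t$, the theorem gives $c',h'$ with
\[
c'y\equiv c_ty,\qquad h'c'\equiv h_tc_t,\qquad h'e\equiv h_tf_t .
\]
Then $h'\models r$, and
\[
h'a^*\equiv h_ta_t\equiv h_tc_t\equiv h'c' .
\]
Thus $a^*\equiv_{h'}c'$. Moreover $c'$ and $b^*$ both have colour $t$. This proves \eqref{goal2} for $(a^*,b^*)$, and hence for $(a,b)$. \qed

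\subsection*{Optimality in Part (2)}

Let $(W,U;E)$ be the random bipartite graph. Put $V=U\times\{0,1\}$ and $\sigma(u,i)=(u,1-i)$. Define $R\subseteq W\times V$ by
\[
R(w,(u,0))\iff E(w,u),\qquad R(w,(u,1))\iff\neg E(w,u).
\]
Let $T$ be the theory of $(W,V;\sigma,R)$. This structure is interpretable in the random bipartite graph, so $T$ is simple and $\emptyset$ is an extension base.

The structure is the Fra\"iss\'e limit of the finite structures in which $\sigma$ is an involution without fixed points and $R(w,v)\leftrightarrow\neg R(w,\sigma v)$ holds. So $T$ eliminates quantifiers, and any sequence of elements of $V$ from distinct $\sigma$-orbits is indiscernible. Hence $v\sim v'\sim\sigma v$ whenever $v,v'\in V$ lie in different orbits, and so $v\eL\sigma v$.

On the other hand, every model contains some $w\in W$, and $R(w,x)$ distinguishes $v$ from $\sigma v$. Therefore $\dm(v,\sigma v)=2$. This completes the proof of Theorem \ref{A}.

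\section{Proof of Theorem \ref{B}}

We use the standard device of adding a torsor; see \cite[Construction C and Remark 5.7]{HP} and \cite{GN}. The elements of $A$ are still named by constants.

Let $\C'=(\C,X)$, where $X$ is a new sort with a regular right action of $G$ and no other structure. This is a monster model of its theory $T'$. Fix $o\in X$. After naming $o$, the structure $\C'$ is just $\C$ with a definable copy of $G$. In particular, no new structure is induced on $\C$, and the definable subsets of $X$ are the sets $oY$ with $Y\subseteq G$ definable in $\C$.

For $k\in G$, let $\lambda_k$ fix $\C$ pointwise and send $og$ to $okg$. This is an automorphism of $\C'$. These automorphisms act transitively on $X$, so all elements of $X$ have the same type $p$ over $\emptyset$.

\medskip\noindent\emph{Step 1: $p$ does not fork in $T'$.}

Let $q$ be a strongly $f$-generic type, and consider the global type $q'=\{oY:Y\in q\}$. A global type that does not divide does not fork, so it suffices to show that $q'$ does not divide.

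Suppose that it does. Then there are $\varphi(x,b)\in q$, implying $x\in G$, and an indiscernible sequence $(o_i,b_i)_{i<\omega}$ beginning with $(o,b)$, such that the sets $o_i\varphi(\C,b_i)$ are $n$-inconsistent for some $n$. Write $o_i=ok_i$. The sets $k_i\varphi(\C,b_i)$ are then $n$-inconsistent, and $b_i\equiv b$ for all $i$.

By Ramsey's theorem, compactness and an automorphism of $\C$, there is an indiscernible sequence $(k_i',b_i')_{i<\omega}$ in $\C$ with the same two properties and with $b_0'=b$. So the set $k_0'\varphi(\C,b)$, which belongs to $k_0'q$, divides in $T$. This contradicts the choice of $q$.

\medskip\noindent\emph{Step 2: for $x\in X$ and $g\in G$, we have $x\sim xg$ if and only if $g\in P$.}

Suppose that $g=k_0^{-1}k_1$, where $(k_i)_{i<\omega}$ is an indiscernible sequence in $G$. Then $(ok_i)_{i<\omega}$ is indiscernible, so $ok_0\sim ok_0g$. Applying a suitable $\lambda_k$ gives $x\sim xg$.

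Conversely, let $(ok_i)_{i<\omega}$ be an indiscernible sequence beginning with $x,xg$. Choose an indiscernible sequence $(k_i')_{i<\omega}$ realizing the Ehrenfeucht--Mostowski type of $(k_i)_{i<\omega}$. Then $(ok_0',ok_1')\equiv(x,xg)$, so $g\equiv(k_0')^{-1}k_1'$. As $P$ is invariant, $g\in P$.

\medskip\noindent\emph{Step 3: $G^{000}_A=G^{00}_A=P^4$.}

The set $P$ is type-definable and symmetric, and contains the identity. Let $H$ be the subgroup it generates. By Step 2, the Lascar strong types in $X$ are the sets $xH$, and
\[
\di(x,xg)\le n\iff g\in P^n .
\]
So $H$ has bounded index. By Step 1 and Theorem \ref{A}(1), $H=P^4$. Hence $H$ is type-definable, and $G^{00}_A\subseteq H$.

The relation $g^{-1}h\in G^{000}_A$ is a bounded invariant equivalence relation on $G$, so it contains $\sim$. Thus $P\subseteq G^{000}_A$, and
\[
H\subseteq G^{000}_A\subseteq G^{00}_A\subseteq H .
\]

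\medskip\noindent\emph{Step 4: if $A$ is a model of $T$, then $H=D^2$.}

We first check that $\emptyset$ is an extension base in $T'$. Any finite tuple of $\C'$, enlarged by $o$, is interdefinable with $(b,o)$ for some tuple $b$ in $\C$. The type of $b$ is finitely satisfiable in the named model $A$, so $b\ind\emptyset$. By Step 1 and (F2), some $x\in X$ satisfies $x\ind b$. Applying a suitable $\lambda_k$, we get $o\ind b$. By (F3), $bo\ind\emptyset$, as required.

Next suppose that $x\equiv_Nxg$ for a model $N\prec\C'$. After applying a suitable $\lambda_k$, we may assume that $o\in N$. Write $x=ok'$. Then $k'\equiv k'g$, so $g\in D$.

For $g\in H$ we have $o\eL og$. Theorem \ref{A}(2) and the previous paragraph give $g\in D^2$. Conversely, elements with the same type over the model $A$ have the same Lascar strong type over $A$. So $D\subseteq G^{000}_A=H$, and $H=D^2$. \qed

\end{document}
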